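\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\size}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp upper bounds on the permanent and a deterministic
$e^{n/\log n}$-approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the permanent of a nonnegative $n\times n$ matrix can be
approximated deterministically within a factor of $e^{n/k}$, in time $2^{O(k)}$
times a fixed polynomial in the input size. In polynomial time this gives a
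factor of $\exp(n/\log n)$, where the best previous factor was
$\exp(O(n(\log\log n)^2/\log n))$.

We also prove the two upper bounds conjectured in the 2014 paper of Gurvits and
Samorodnitsky: the sharp inequality
$\Per(A)\le 2^{n/2}\prod_{i,j}(1-a_{ij})^{1-a_{ij}}$ for stochastic matrices, and
Samorodnitsky's extension of Bregman's theorem to nonnegative matrices.
\end{abstract}

\section{Introduction}
Let $A=(a_{ij})$ be a nonnegative $n\times n$ matrix. Its permanent,
\[
\Per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)},
\]
is the total weight of the perfect matchings between its rows and its columns.
Computing it is $\#P$-hard \cite{Valiant}, but a randomized algorithm approximates
it efficiently to any precision \cite{JSV}. Much less is known about deterministic
algorithms. For general matrices there have been two approaches.

\medskip\noindent{\bf Scaling and the Bethe approximation}:
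Linial, Samorodnitsky and Wigderson \cite{LSW} scaled $A$ to a doubly stochastic
matrix and obtained a factor of $e^n$. Gurvits and Samorodnitsky \cite{GS} reduced
the factor to $2^n$ by showing that, for doubly stochastic $A$,
\begin{equation}\label{eq:GS}
F(A)\le \Per(A)\le 2^nF(A),\qquad F(A)=\prod_{i,j}(1-a_{ij})^{1-a_{ij}}.
\end{equation}
Anari and Rezaei \cite{AR} proved that a different estimate, the Bethe permanent,
is accurate within $2^{n/2}$. The base was then lowered below $\sqrt2$ in
\cite{Anari,NP}.

\medskip\noindent{\bf Counting all matchings}:
Gamarnik and Katz \cite{GK} approximated the number of perfect matchings of an
expander by a weighted count of all its matchings. Two recent papers make this
work for every matrix, after reweighting. Dong and Jain \cite{DJ} obtain
$(1+\epsilon)^n$ for each fixed $\epsilon>0$. Kudria, Luo and Majid \cite{KLM}
obtain $e^{n/k}$ in time $2^{O(k\log^2k)}$ times a polynomial. Their
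polynomial-time factor, $\exp(O(n(\log\log n)^2/\log n))$, is the best one we know
of. For graphs of bounded degree they get $\exp(O(n\log\log n/\log n))$.

\subsection{Our results}
We contribute to both approaches. Logarithms are natural, $\size A$ is the bit
size of a rational matrix $A$, and a matrix is \emph{stochastic} if its rows are
probability vectors.

\subsubsection*{The algorithm}
\begin{theorem}\label{thm:approx}
A deterministic algorithm, given a nonnegative rational $n\times n$ matrix $A$ and
an integer $k\ge1$, finds in time $2^{O(k)}\size A^{O(1)}$ a number between
$\Per(A)$ and $e^{n/k}\Per(A)$. In particular, for any fixed $c>0$, a factor of
$\exp(cn/\log n)$ is achieved in polynomial time.
\end{theorem}

The logarithm of the permanent is a sum of logarithms of zeros of the matching
polynomial. We replace each logarithm by a polynomial of degree $O(k)$, and minimize
over scalings of $A$. There are two main points. The function to be minimized is
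\emph{exactly} convex, although the degree is too low to approximate gradients to
better than constant relative accuracy. And it can be evaluated in time
$2^{O(k)}\size A^{O(1)}$ even when $A$ is dense.

\subsubsection*{Upper bounds}
We find the best constant in \eqref{eq:GS}. This proves Conjecture~1.5 of
\cite{GS}, which goes back to \cite{Gur11}.

\begin{theorem}\label{thm:sharp}
If $A$ is stochastic, then $\Per(A)\le 2^{n/2}F(A)$.
\end{theorem}

Equality holds for direct sums of $2\times2$ blocks with all entries $1/2$.
We also prove the conjecture of Samorodnitsky \cite{Sam} that appears as
Conjecture~2.3 in \cite{GS}. Let $\phi_0(x)=\Gamma(1+1/x)^{-x}$ for $0<x\le1$, and
$\phi_0(0)=0$.

\begin{theorem}\label{thm:bregman}
If $A$ is stochastic, then the matrix $(\phi_0(a_{ij}))$ has permanent at most $1$.
\end{theorem}

\noindent{\bf Discussion}. The result one would most like is a deterministic fully
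polynomial approximation scheme. We do not obtain one. Theorem~\ref{thm:approx}
does reach a natural threshold. Suppose a factor of $\exp(o(n/\log n))$ were
achievable in polynomial time. Apply such an algorithm to the direct sum of
$2^{\delta m}$ copies of an $m\times m$ matrix, and take the corresponding root.
This gives a deterministic $(1+o(1))$-approximation in time $2^{O(\delta m)}$ times
a polynomial, for every $\delta>0$. To our knowledge no such algorithm is known.

\medskip\noindent{\bf Organization}: Section~\ref{sec:bounds} sets our bounds
beside the known ones. Sections~\ref{sec:alg} and~\ref{sec:upper} prove the three
theorems, deferring several claims to Sections~\ref{sec:fullalg}
and~\ref{sec:fullupper}.

\section{Bounds for the permanent}\label{sec:bounds}
\subsection{Bounds by the matching polynomial}
View $A$ as a weighted complete bipartite graph on the set $V$ of its $2n$
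\emph{lines}, that is, rows and columns. The matching polynomial is
\[
Z_A(x)=\sum_{M}\ \prod_{ij\in M}a_{ij}\prod_{v\text{ unmatched}}x_v ,
\]
where $M$ ranges over all matchings. Let $A$ have positive entries. For
$\zeta\in\R^V$ put $B(\zeta)=(a_{ij}e^{-\zeta_i-\zeta_j})$, and let $\D_\sigma$ be
the convex set of those $\zeta$ for which all line sums of $B(\zeta)$ are at most
$\sigma$. By the Heilmann--Lieb theorem \cite{HL} (see also
Section~\ref{sec:tree}), for $\zeta\in\D_{1/16}$,
\[
Z_{B(\zeta)}(z\one)=\prod_{l=1}^n(z^2+t_l),\qquad 0<t_l=t_l(\zeta)\le 1/4 .
\]
Hence, for $\eta>0$,
\begin{equation}\label{eq:f}
\log\Per(A)=\sum_v\zeta_v+\sum_l\log t_l,\qquad
f_\eta(\zeta):=\log Z_A(\eta e^\zeta)=\sum_v\zeta_v+\sum_l\log(\eta^2+t_l).
\end{equation}

The plan of minimizing a convex polynomial substitute for $\log Z_A$ over scalings
is due to Dong and Jain \cite{DJ}, who build on Barvinok's interpolation method
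\cite{Barvinok}. They restore convexity by adding a regularizer, and evaluate a
substitute of degree $d$ in time $n^{O(d)}$. Kudria, Luo and Majid \cite{KLM} use
correlation decay. For an error of $n/k$ their recursion has depth $O(k\log k)$ and
branching $k^{O(1)}$, and these account for the two logarithms in their running
time.

\medskip\noindent{\bf Our results:} Degree $O(k)$ is enough, and no regularizer is
needed.

\begin{theorem}\label{thm:relax}
For each $k\ge1$ there is a polynomial $L$ of degree $O(k)$ such that, for every
positive $A$, the function
\[
\Phi(\zeta)=\sum_v\zeta_v+\sum_l L(t_l(\zeta))
\]
is convex on $\D_{1/16}$, and its infimum there lies between $\log\Per(A)$ and
$\log\Per(A)+48n/k$.
\end{theorem}

\subsection{Bounds by rows}
Bregman \cite{Bregman} bounded the permanent of a $0,1$ matrix with row sums $r_i$
by $\prod_i(r_i!)^{1/r_i}$. Bounds for nonnegative matrices, again with one factor
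per row, were given in \cite{Soules,Sam,GS}. The argument of \cite{GS} gives about
$1.9022^n$ in \eqref{eq:GS}, as noted in \cite{AR}.

The Bethe permanent is the maximum of $F(P)\prod_{i,j}(a_{ij}/p_{ij})^{p_{ij}}$
over doubly stochastic $P$. The bound in \cite{AR} is proved with $P$ equal to the
matrix of marginals of a random perfect matching. It does not improve
\eqref{eq:GS}, which corresponds to $P=A$.

\medskip\noindent{\bf Our results:} Theorem~\ref{thm:sharp} shows that $P=A$ works
as well. After scaling, it implies the bound of \cite{AR} on the Bethe permanent,
and shows that the simpler algorithm of \cite{GS} has the same worst-case accuracy.
Theorem~\ref{thm:bregman} contains Bregman's theorem as the case in which each row
is constant on its support.

\section{Proof of the approximation theorem}\label{sec:alg}
Put $\eta=1/k$. We need three lemmas. The first is a version, for row and column
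scalings, of a bound proved in \cite{KLM} for arbitrary changes of edge weights.

\begin{lemma}\label{lem:scaling}
For positive $A$ there is $\zeta^*\in\D_{1/64}$ with
$f_\eta(\zeta^*)\le\log\Per(A)+24\eta n$.
\end{lemma}

\begin{lemma}\label{lem:poly}
There is a polynomial $L$ of degree $O(k)$ such that, for every positive $A$,
\[
0\le\Phi-\log\Per(A)\le 2\bigl(f_\eta-\log\Per(A)\bigr)
\quad\text{and}\quad 0\preceq\nabla^2\Phi\preceq2\nabla^2f_\eta
\quad\text{on }\D_{1/16}.
\]
The coefficients of $L-\log(\eta^2+1/4)$ are rational, have absolute value
$2^{O(k)}$, and can be computed in time $k^{O(1)}$.
\end{lemma}

These two lemmas give Theorem~\ref{thm:relax}. The third lets us evaluate $\Phi$.

\begin{lemma}\label{lem:moments}
Let $B$ be a nonnegative rational $n\times n$ matrix, with
$Z_B(z\one)=\prod_l(z^2+t_l)$. Given integers $m\ge\log n$ and $1\le r\le m$, one
can compute $\sum_lt_l^r$ with relative error at most $2^{-m}$ in deterministic time
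$2^{O(m)}\size B^{O(1)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
It suffices to find $\log\Per(A)$ within $O(n/k)$ when $\log n\le k\le n$. Indeed,
we may multiply $k$ by a constant or raise it to $\log n$, and for $k>n$ we may use
Ryser's exact formula.

Clear denominators, and test whether $\Per(A)=0$ by a matching algorithm. If it is
not, then $\Per(A)\ge1$, and replacing each zero entry by
$1/(n!\,\max_{ij}a_{ij}^n)$ at most doubles the permanent. So assume $A$ is
positive.

Take $\zeta^*$ from Lemma~\ref{lem:scaling}. Adding a constant on the rows and
subtracting it on the columns changes nothing, so assume one coordinate of $\zeta^*$
is $0$. With $A_{ij}$ denoting $A$ without row $i$ and column $j$, we have
\[
a_{ij}\le e^{\zeta_i^*+\zeta_j^*},\qquad
\eta^2e^{\zeta^*_i+\zeta^*_j}\Per(A_{ij})\le Z_A(\eta e^{\zeta^*})\le e^{24n}\Per(A).
\]
Thus $\|\zeta^*\|_2\le R$ for an explicit $R=\size A^{O(1)}$.

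The power sum $\sum_lt_l^r$ is a homogeneous polynomial of degree $r$ in the entries
of $B(\zeta)$, with nonnegative coefficients (see \eqref{eq:trees}). On $\D_{1/16}$
it is at most $n$, so its partial derivatives in $\zeta$ are at most $rn$ in absolute
value. Hence $\|\nabla\Phi\|_2\le2^{O(k)}$ there. By rounding $B(\zeta)$ and using
Lemma~\ref{lem:moments} with $m=O(k+\log\size A)$, we can evaluate $\Phi$ to any
inverse polynomial accuracy. Also $\partial_v^2f_\eta$ is the variance of an
indicator, so $0\le\partial_v^2\Phi\le1/2$. Finite differences therefore give
$\nabla\Phi$ on $\D_{1/24}$ to inverse polynomial accuracy.

Start at $\zeta=0$ and repeat the following step. Estimate the line sums of
$B(\zeta)$, so as either to find one exceeding $1/32$ or to certify that
$\zeta\in\D_{1/24}$. In the first case let $g$ be the gradient of the logarithm of
that line sum. In the second case record $\Phi(\zeta)$ within $1$, and let
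$g=\nabla\Phi(\zeta)$. In both cases $g$ is computed on a fixed grid, with error at
most $1/(10R)$ in norm. Move to $\zeta-g/(2\Lambda^2)$, where $\Lambda=2^{O(k)}$ is
an upper bound for $\|g\|_2$.

Call $\zeta$ \emph{good} if it falls in the second case and
$\Phi(\zeta)\le\Phi(\zeta^*)+1$. If $\zeta$ is not good and
$\|\zeta-\zeta^*\|_2\le R$, convexity gives
$\langle g,\zeta-\zeta^*\rangle\ge\log2-1/10>1/2$. The step then decreases
$\|\zeta-\zeta^*\|_2^2$ by at least $1/(4\Lambda^2)$. So a good point occurs within
$4\Lambda^2R^2+1$ steps, and before $\|\zeta\|_2$ exceeds $2R$. Stop when either
limit is reached, and return the least recorded value. By the first two lemmas, it
lies between $\log\Per(A)-1$ and $\log\Per(A)+48n/k+2$.
\end{proof}

\section{Proofs of the upper bounds}\label{sec:upper}
Order the columns uniformly at random. For $q\in\R_+^n$ and $q_j>0$, let
\[
S_j(q)=q_j+\sum_{l\text{ after }j}q_l,\qquad \omega_j(q)=\exp\E\log S_j(q).
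\]
We may generate the set of indices after $j$ by choosing $U$ uniformly in $[0,1]$,
and then including each $l\ne j$ independently with probability $U$.

Call $b\in\R^n_+$ \emph{admissible} if for every probability vector $p$ supported
within the support of $b$ there is $q\in\R_+^n$, positive on the support of $p$, with
\[
\sum_{j:\,p_j>0} p_j\log\frac{b_j\,\omega_j(q)}{q_j}\le0 .
\]
The next lemma is Radhakrishnan's entropy argument \cite{Rad}, in the form used in
\cite{AR} with $q=p$.

\begin{lemma}\label{lem:entropy}
If all rows of $B$ are admissible, then $\Per(B)\le1$.
\end{lemma}
\begin{proof}
Assume $\Per(B)>0$, and let $\mu(\sigma)=\prod_ib_{i\sigma(i)}/\Per(B)$. Let $p_i$ be
the law of $\sigma(i)$, and let $q_i$ be the vector that admissibility provides.
Fix an order of the rows. Let each row $i$ in turn choose an unused column $j$ with
probability proportional to $q_{ij}$, stopping if this is impossible. Let
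$\nu(\sigma)$ be the probability of obtaining $\sigma$. The inequality
$\E_\mu\log(\mu/\nu)\ge0$ reads
\[
\log\Per(B)\le\sum_i\E_\mu\log\Bigl(\frac{b_{i\sigma(i)}}{q_{i\sigma(i)}}
\Bigl(q_{i\sigma(i)}+\sum_{i'\text{ after }i}q_{i\sigma(i')}\Bigr)\Bigr).
\]
Average over the order of the rows. For fixed $\sigma$ the induced order of the
columns is uniform, so the right side becomes
$\sum_{i,j}p_{ij}\log(b_{ij}\omega_j(q_i)/q_{ij})\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bregman}}
Let $a$ be a probability vector. We show that $(\phi_0(a_j))_j$ is admissible, with
$q=p$. Discard the coordinates with $a_j=0$. We need
\begin{equation}\label{eq:breg}
\sum_{j:\,p_j>0}p_j\Bigl(a_j\log\Gamma(1+1/a_j)-\E\log\frac{S_j(p)}{p_j}\Bigr)\ge0 .
\end{equation}
For $r\ge1$ let
\[
g_r(t)=e^{-t}\int_0^1\bigl(1-U(1-e^{-t})\bigr)^{r-1}dU
=\frac{e^{-t}(1-e^{-rt})}{r(1-e^{-t})}.
\]
Malmst\'en's formula \cite[\S1.9]{Erdelyi} and Frullani's integral state that
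\[
\frac{\log\Gamma(1+r)}r=\int_0^\infty\bigl(e^{-t}-g_r(t)\bigr)\frac{dt}t,\qquad
\log\frac{S_j}{p_j}=\int_0^\infty\bigl(e^{-tp_j}-e^{-tS_j}\bigr)\frac{dt}t .
\]
Substitute $tp_j$ for $t$ in the first. The left side of \eqref{eq:breg} becomes
\begin{equation}\label{eq:breg2}
\int_0^\infty\sum_jp_j\bigl(\E e^{-tS_j}-g_{1/a_j}(tp_j)\bigr)\frac{dt}t .
\end{equation}
Put $y_j=1-e^{-tp_j}$, and define
\[
H(t)=\int_0^1\Bigl(\sum_ja_j(1-Uy_j)^{1/a_j}-\prod_j(1-Uy_j)\Bigr)\frac{dU}U .
\]
The inequality of arithmetic and geometric means, with weights $a_j$, gives $H\ge0$.
Since $\E e^{-tS_j}=e^{-tp_j}\int_0^1\prod_{l\ne j}(1-Uy_l)\,dU$, the sum in
\eqref{eq:breg2} is exactly $H'(t)$. We have $H(0)=H'(0)=0$, and $H$ is bounded
because $H'$ decays exponentially. Integrating by parts, \eqref{eq:breg2} equals
$\int_0^\infty H(t)t^{-2}dt\ge0$. \qed

\subsection{Proof of Theorem~\ref{thm:sharp}}
Let $e_r$ be the elementary symmetric polynomial of degree $r$, and let
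$\kappa=0.731$. We use the following general bound.

\begin{theorem}\label{thm:cubic}
If every row $b$ of a nonnegative matrix $B$ satisfies
$\sum_jb_j^2+\kappa e_3(b)\le1$, then $\Per(B)\le1$.
\end{theorem}

\begin{lemma}\label{lem:row}
Let $a$ be a probability vector and $N=\sqrt2\prod_j(1-a_j)^{1-a_j}$. Then
$N\sum_ja_j^2+\kappa e_3(a)\le N^3$.
\end{lemma}

Divide each row of a stochastic matrix $A$ by its number $N$. By the lemma,
Theorem~\ref{thm:cubic} applies to the resulting matrix. The product of the divisors
is $2^{n/2}F(A)$, and Theorem~\ref{thm:sharp} follows. \qed

\section{Full proofs of the claims for the algorithm}\label{sec:fullalg}
\subsection{The path tree, and a comparison of Hessians}\label{sec:tree}
We begin with standard identities \cite{HL,Godsil}. Let $B$ be nonnegative, and
write $b_{uv}$ for the weight between $u,v\in V$, which is $0$ if they are on the
same side. Write $Z=Z_B$, and $Z^{P}$ for the matching polynomial with the vertices
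of $P$ deleted. Paths are directed and simple, and may have length $|P|=0$. Put
\[
\psi(P)=(-\ii)^{|P|}\,\frac{Z^P(x)}{Z(x)}\prod_{e\in P}\sqrt{b_e}.
\]
As a function of $x$, this is unchanged when $P$ is reversed.

The paths starting at $u$ form a tree, in which the parent of a path is obtained by
dropping its last edge $e$. Give this tree edge the weight $\sqrt{b_e}$, and let
$T_u$ be the weighted adjacency matrix. Let $\delta_u$ be the unit vector at the
root, $\psi_u$ the restriction of $\psi$ to this tree, and $\Pi_w$ the projection
onto the paths ending at $w$. The recurrence
$Z=x_vZ^v+\sum_wb_{vw}Z^{vw}$, applied at the last vertex $v$ of a path with its
earlier vertices deleted, says precisely that
\begin{equation}\label{eq:res}
(X+\ii T_u)\psi_u=\delta_u,\qquad X=\sum_wx_w\Pi_w .
\end{equation}
Suppose $Z(x)\neq0$ and $G_u=(X+\ii T_u)^{-1}$ exists, as is the case for positive
$x$. The matrix $G_u$ is symmetric. Writing $\partial_w=\partial/\partial x_w$, we get
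\begin{equation}\label{eq:der}
\partial_u\log Z=\delta_u^{T}G_u\delta_u,\qquad
\partial_w\psi_u=-G_u\Pi_w\psi_u,\qquad
\partial_u\partial_v\log Z=-\sum_{P:\,u\to v}\psi(P)^2 .
\end{equation}
For positive $x$, draw a matching with probability proportional to its term in
$Z(x)$. By the last formula, the events that distinct $u$ and $v$ are unmatched have
nonnegative covariance if $u,v$ are on opposite sides, and nonpositive covariance
otherwise.

Now let all line sums of $B$ be at most $1/16$. The part of $T_u$ that maps parents
to children has orthogonal columns of length at most $1/4$, so $\|T_u\|\le1/2$. Let
$I$ be the segment $[-\ii/2,\ii/2]$. At $x=z\one$ with $z\notin I$ we have
$\|G_u\|\le1/\dist(z,I)$. Also $Z(z\one)\ne0$. Otherwise \eqref{eq:res}, with
denominators cleared, would give $Z^u(z\one)=0$, and we could continue down to the
empty graph.

The next lemma is the source of convexity. It bounds the Hessian at a complex point
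by the Hessian at a real point, in every direction. A comparison of this kind
between real points is known for determinants \cite{JLT}.

\begin{lemma}\label{lem:hess}
Let $\zeta\in\D_{1/16}$ and $g\in\R^V$. For $z\notin I$ put
$h(z)=\frac{d^2}{d\tau^2}\log Z_A(ze^{\zeta+\tau g})\big|_{\tau=0}$.
If a curve avoiding $I$ joins $\eta$ to $z$, and $\lambda=\int|dz'|/\dist(z',I)$
along it, then
\[
|h(z)|\le(|z|/\eta)^2e^{4\lambda}\,h(\eta).
\]
\end{lemma}
\begin{proof}
Take $B=B(\zeta)$ and $x=z\one$. Let $y=g$ on the rows and $y=-g$ on the columns.
Every matching misses equally many rows and columns. So the Hessian, written in the
variables $y$, has zero row sums, and is determined by its off-diagonal entries.
By \eqref{eq:der},
\[
h(z)=\frac{z^2}2\sum_{u,v}\sum_{P:\,u\to v}(-1)^{|P|}\psi(P)^2(y_u-y_v)^2 .
\]
Let $Y_u=\sum_w(y_w-y_u)\Pi_w$, and
\[
\mathcal E(z)=\sum_{u,v}\sum_{P:\,u\to v}|\psi(P)|^2(y_u-y_v)^2=\sum_u\|Y_u\psi_u\|^2 .
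\]
Then $|h(z)|\le|z|^2\mathcal E(z)/2$ and $h(\eta)=\eta^2\mathcal E(\eta)/2$. For any $w$,
\[
(y_u-y_v)^2=(y_v-y_u)(y_w-y_u)+(y_u-y_v)(y_w-y_v).
\]
Reversing $P$ exchanges the two terms and preserves $\psi(P)$ and
$\partial_w\psi(P)$. Therefore
\begin{align*}
\frac{\partial\mathcal E}{\partial z}
&=\sum_{u,v,w}\sum_{P:\,u\to v}(y_u-y_v)^2\,\overline{\psi(P)}\,\partial_w\psi(P)\\
&=2\sum_{u,v,w}\sum_{P:\,u\to v}(y_v-y_u)(y_w-y_u)\,\overline{\psi(P)}\,\partial_w\psi(P)
=-2\sum_u(Y_u\psi_u)^*G_u(Y_u\psi_u).
\end{align*}
So $|d\mathcal E|\le4\mathcal E\,|dz|/\dist(z,I)$, and Gronwall's inequality gives
$\mathcal E(z)\le e^{4\lambda}\mathcal E(\eta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:scaling}}
Put $\delta=8\eta$. We find a positive $x$ such that
$Z_A(x)\le e^{3\delta n}\Per(A)$ and all line sums of $(a_{ij}/(x_ix_j))$ are at
most $\delta^{-2}$. Then $\zeta^*=\log(x/\eta)$ is as required.

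\medskip\noindent{\bf First step:} We adapt Gurvits's capacity argument
\cite{Gur08}. Let $p(y)=\prod_i(Ay)_i$. For $0\le m\le n$ define
\[
C_m=\inf_{y_{m+1},\dots,y_n>0}\Bigl[\prod_{j>m}(\partial_j+\delta^2/y_j)\,
\partial_1\cdots\partial_m\,p\Bigr](0,\dots,0,y_{m+1},\dots,y_n),
\]
so that $C_n=\Per(A)$. We claim that $C_{m-1}\le e^{2\delta}C_m$. Fix
$y_{m+1},\dots,y_n$, and let
\[
q(t)=\Bigl[\prod_{j>m}(\partial_j+\delta^2/y_j)\,\partial_1\cdots\partial_{m-1}\,p\Bigr]
(0,\dots,0,t,y_{m+1},\dots,y_n).
\]
Call a real polynomial stable if it is identically zero or does not vanish when all
variables lie in the open upper half-plane. The polynomial $p$ is stable. Stability
is preserved by $\partial_j+c$ for real $c$, and by fixing a variable at a real value
(see \cite{Wagner}). So $q$ has only real zeros. Its coefficients are nonnegative,
and $q'(0)\ge\Per(A)>0$. It suffices to show that
\[
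\inf_{t>0}\bigl(q'(t)+\delta^2q(t)/t\bigr)\le e^{2\delta}q'(0).
\]
If $q(0)=0$, let $t\to0$. Otherwise $q(t)=q(0)\prod_l(1+\alpha_lt)$ with
$\alpha_l\ge0$. At $t=\delta q(0)/q'(0)$ we get $q(t)\le e^\delta q(0)$ and
$q'(t)\le e^\delta q'(0)$, so the expression is at most $(1+\delta)e^\delta q'(0)$.
This proves the claim, and thus $C_0\le e^{2\delta n}\Per(A)$.

\medskip\noindent{\bf Second step:} By the product rule, the function minimized in
$C_0$ is $Z_A(x)$, with $x_i=(Ay)_i$ on the rows and $x_j=\delta^2/y_j$ on the
columns. It is homogeneous of degree $0$ in $y$ and is at least
$\delta^{2n}p(y)/\prod_jy_j$, so it attains its minimum. At a minimizer, let $\mu_v$
be the probability that $v$ is unmatched, and let $s_{ij}=a_{ij}y_j/x_i$. The matrix
$(s_{ij})$ is stochastic, and $a_{ij}/(x_ix_j)=\delta^{-2}s_{ij}$. Stationarity in
$y_j$ gives $\mu_j=\sum_is_{ij}\mu_i$. Hence
\[
1\ge\sum_i\Pr[ij\in M]=\delta^{-2}\sum_is_{ij}\Pr[i,j\text{ both unmatched}]
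\ge\delta^{-2}\sum_is_{ij}\mu_i\mu_j=\delta^{-2}\mu_j^2 ,
\]
that is, $\mu_j\le\delta$ for each column $j$.

Let $c_j=\sum_is_{ij}$, and multiply $x_j$ by $1+c_j$, one column at a time. After
this all line sums are at most $\delta^{-2}$. Raising the variables of other columns
does not increase $\mu_j$, so step $j$ multiplies $Z_A$ by at most $1+\delta c_j$.
Since $\sum_jc_j=n$, the total factor is at most $e^{\delta n}$. \qed

\subsection{Proof of Lemma~\ref{lem:poly}}
Let $C$ be a large absolute constant, and let $d$ be the least odd integer with
$d\ge Ck$. The function $J(z)=\sinh(d\arcsinh z)/z$ is an even polynomial. Its
coefficients are, up to sign, those of the $d$th Chebyshev polynomial.

Consider the rectangle $|\Re z|\le\eta/4$, $|\Im z|\le3/4$, with boundary $\mathcal C$.
On the rectangle $|1+z^2|\ge1/4$, and $\arcsinh$ is imaginary on the imaginary axis.
Hence $|\Re\arcsinh z|\le\eta/2$, whereas $\arcsinh\eta\ge0.88\eta$. With
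$\theta=4e^{-0.38C}$, which we take to be at most $1/5$, it follows that on the
rectangle
\begin{equation}\label{eq:J}
|J(z)/J(\eta)|\le\min\{\theta\eta/|z|,\ 4\theta\}.
\end{equation}
The second bound follows from the first by the maximum principle. Define $Q$ and $L$ by
\[
Q(-z^2)=\bigl(J(z)/J(\eta)\bigr)^{11},\qquad
L(t)=\log(\eta^2+\tfrac14)-\int_t^{1/4}\frac{1-Q(s)}{\eta^2+s}\,ds .
\]
Since $Q(-\eta^2)=1$, this $L$ is a polynomial of degree $O(k)$. The claims about its
coefficients follow from $J(\eta)\ge1$ and long division. Moreover,
\[
\Phi-f_\eta=\sum_lE(t_l),\qquad\text{where}\quad E(t)=\int_t^{1/4}\frac{Q(s)}{\eta^2+s}\,ds .
\]

\noindent{\bf The values.} By \eqref{eq:J},
$|Q(s)|\le17\theta^2\eta^2/(\eta^2+s)$ on $[0,1/4]$. Hence
$|E(t)|\le\eta^2/(\eta^2+t)\le\log(1+\eta^2/t)$. By \eqref{eq:f}, this gives
$|\Phi-f_\eta|\le f_\eta-\log\Per(A)$.

\medskip\noindent{\bf The Hessian.} The function $E(-z^2)$ is analytic for
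$|\Re z|<\eta$, and $\mathcal C$ encloses the zeros $\pm\ii\sqrt{t_l}$. So
\[
\Phi-f_\eta=\frac1{4\pi\ii}\oint_{\mathcal C}E(-z^2)\,
\frac{\partial}{\partial z}\log Z_A(ze^\zeta)\,dz .
\]
Differentiate twice in a direction $g$, and integrate by parts. With $h$ as in
Lemma~\ref{lem:hess},
\begin{equation}\label{eq:contour}
g^T(\nabla^2\Phi)g-h(\eta)=-\frac1{2\pi\ii}\oint_{\mathcal C}
\frac{z\,Q(-z^2)}{\eta^2-z^2}\,h(z)\,dz .
\end{equation}
Let $z\in\mathcal C$. As $h$ is even, in bounding $h(z)$ we may assume $\Re z\ge0$.
Put $\rho=|z|+\eta\le5|z|$, and use the polygonal curve
$\eta\to\rho\to\rho+\ii\Im z\to z$. Its three legs contribute at most
$\log(\rho/\eta)$, $1$ and $\log(4\rho/\eta)+1$ to $\lambda$. Lemma~\ref{lem:hess}
gives $|h(z)|\le C_1(|z|/\eta)^{10}h(\eta)$, with an absolute constant $C_1$
independent of $C$. Also $|\eta^2-z^2|\ge|z|^2$ on $\mathcal C$. By \eqref{eq:J}, the
absolute value of \eqref{eq:contour} is at most
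\[
C_1\theta^{11}h(\eta)\oint_{\mathcal C}\frac{\eta\,|dz|}{|z|^2}=O(\theta^{11})\,h(\eta).
\]
For $C$ large enough this is at most $h(\eta)=g^T(\nabla^2f_\eta)g$. \qed

\subsection{Proof of Lemma~\ref{lem:moments}}
For graphs of bounded degree, such power sums can be computed exactly \cite{PR}. For
dense graphs we use recursive two-coloring, as in algorithms for finding and counting
paths \cite{KMRR,BLSZ}. There are two differences here. Vertices may repeat, and the
precision has to be exponentially fine. We handle the first by interpolation, and the
second by sharing one precision budget among the levels of the recursion, as in
Smolyak's quadrature \cite{Smolyak}.

Expanding the first formula of \eqref{eq:der} at $x=z\one$, $z\to\infty$, gives
$2\sum_lt_l^r=\sum_u\delta_u^TT_u^{2r}\delta_u$. A closed walk from the root of a
path tree is encoded by a labeled plane tree, with a new node for each step away from
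the root. Hence
\begin{equation}\label{eq:trees}
2\sum_lt_l^r=\sum_\tau\ \sum_{\varphi\text{ valid}}\ \prod_{aa'\in\tau}b_{\varphi(a)\varphi(a')} .
\end{equation}
Here $\tau$ ranges over the at most $4^r$ rooted plane trees with $r$ edges. A labeling
$\varphi$ of the nodes of $\tau$ by elements of $V$ is \emph{valid} if no node has the
same label as one of its proper ancestors. Fix $\tau$, and consider only labelings of
nonzero weight.

\medskip\noindent{\bf First step: splitting the tree.}
A \emph{piece} is a subtree of $\tau$. Its \emph{terminals} are its nodes that meet
edges outside it. A \emph{split} divides the edges of a piece $K$ into two pieces
$K',K''$ with a single common node $c$. Name them so that $c$ is the top node of
$K''$. Let $X$ be the set of proper ancestors of $c$ in $K$, and $Y$ the set of nodes
of $K''$ other than $c$. Each ancestor--descendant pair of $K$ lies in $K'$, in $K''$,
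or in $X\times Y$. So if $\tau$ is split repeatedly down to single edges, then
$\varphi$ is valid if and only if $\varphi(X)\cap\varphi(Y)=\emptyset$ for each of the
$r-1$ splits.

We choose the splits as follows. Split a piece with at most two terminals at a
centroid, so that each part has at most $2/3$ of its edges. If a part has three
terminals, at most two further splits at their median leave pieces with at most two
terminals. Thus every piece has at most three terminals. Along any chain of nested
pieces there are $O(\log 2r)$ splits, and the sizes sum to $O(r)$.

\medskip\noindent{\bf Second step: testing one split.}
We use the following result of Even, Goldreich, Luby, Nisan and Veli\v ckovi\'c
\cite{EGLNV}. Given a rational $p\in[0,1]$, an integer $j$ and $\epsilon>0$, there is
a multiset of $(2^j\epsilon^{-1}\log 2n)^{O(1)}$ sets $T\subseteq V$ such that, for
all disjoint $U,U'\subseteq V$ with $|U|+|U'|\le j$,
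\[
\bigl|\Pr[U\subseteq T,\ U'\cap T=\emptyset]-p^{|U|}(1-p)^{|U'|}\bigr|\le\epsilon .
\]
It can be constructed in time polynomial in its size, $n$ and the bit size of $p$.

Consider a split of a piece with $j$ nodes. Let $p_i=i/(2j)$ for $0\le i\le j$. The
Lagrange coefficients $\lambda_i$ for extrapolating from these points to $1$ satisfy
$\sum_i\lambda_ip_i^s=1$ for $0\le s\le j$, and $|\lambda_i|\le\binom{2j}j\binom ji$.
For each \emph{level} $\ell\ge0$, take the multisets above with $p=p_i$ and
$\epsilon=16^{-j}4^{-\ell}$, and put
\[
\chi_\ell(\varphi)=\sum_{i=0}^j\frac{\lambda_i}{(1-p_i)^{|X|}}\,
\Pr\nolimits_{i,\ell}[\varphi(Y)\subseteq T,\ \varphi(X)\cap T=\emptyset].
\]
This vanishes if $\varphi(X)$ meets $\varphi(Y)$. If $\varphi$ is valid, then
$|\varphi(X)|=|X|$, and so $|\chi_\ell(\varphi)-1|\le4^{-\ell}$.

With $\chi_{-1}=0$, attach to the split the power series
$\sum_{\ell\ge0}(\chi_\ell-\chi_{\ell-1})w^\ell$. For valid $\varphi$, its value at
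$w=1$ is $1$, and the absolute values of its terms at $w=2$ sum to at most $7$.
Multiply the series of all splits, and add up the coefficients of degree at most $4m$.
The result is $0$ for invalid $\varphi$. For valid $\varphi$ it is within
$7^r2^{-4m}\le2^{-m}$ of $1$. All terms of \eqref{eq:trees} are nonnegative, so we may
use this number in place of the indicator of validity.

\medskip\noindent{\bf Third step: the recursion.}
A call receives a piece $K$, a set of allowed labels for each of its nodes, and a
budget $d\le4m$. Consider the product of the edge weights of $K$ and of the series of
the splits inside $K$. For each labeling of the terminals, the call returns the sum of
this product over all allowed extensions, up to degree $d$ in $w$.

A single edge is handled directly. Otherwise, go over all $\ell\le d$ and all sets $T$
occurring in $\chi_\ell$ or $\chi_{\ell-1}$. Restrict the labels of $X$ to
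$V\setminus T$ and those of $Y$ to $T$, and call $K'$ and $K''$ with budget $d-\ell$.
Multiply the two tables, summing over the label of $c$ unless $c$ is a terminal of
$K$. Add the result to the output, multiplied by $w^\ell$ and by the coefficient of
$T$. Each such multiplication involves at most $(2n)^4$ labelings.

A chain of $h=O(\log2m)$ nested calls is determined by its pieces, its levels and its
sets $T$. There are at most $2^h$ choices of pieces. The levels sum to at most $4m$,
so there are at most $2^{4m+h}$ choices of levels. The sizes of the pieces sum to
$O(m)$, so there are $2^{O(m)}(\log2n)^{O(h)}=2^{O(m)}$ choices of sets. Hence there
are $2^{O(m)}$ calls. All numbers have a common denominator of bit size
$(m\size B)^{O(1)}$, and the lemma follows. \qed

\section{Full proofs of the claims for the upper bound}\label{sec:fullupper}
\subsection{Proof of Theorem~\ref{thm:cubic}}
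We show that a nonzero $b\ge0$ with $\sum_jb_j^2+\kappa e_3(b)\le1$ is admissible.
Discard its zero coordinates.

\medskip\noindent{\bf First step: estimating $\omega_j$.}
Let $q$ be a positive probability vector, and let $\epsilon_j$ be $e_2$ of $q$ with
the coordinate $j$ removed. As in \cite{AR}, pair each order with its reverse, and let
$S_j'$ be the sum for the reversed order. Then
$S_jS_j'=q_j+(S_j-q_j)(S_j'-q_j)$, and the expectation of this given $U$ is
$q_j+2U(1-U)\epsilon_j$. By Jensen's inequality,
\[
q_j\le\omega_j(q)^2\le\exp\int_0^1\log\bigl(q_j+2U(1-U)\epsilon_j\bigr)\,dU .
\]
Let $g(y)=\exp\int_0^1\log(y+2U(1-U))\,dU$. Then $g(y)\le y+1/3$. Also $g'\ge1$, since
$g'$ is the ratio of a geometric mean to a harmonic mean. With $d>0$ defined by
$d(1+d)=1/20$, direct integration gives
$g(0.1)=2e^{-2}(1+d)^{2+2d}d^{-2d}=0.3990\ldots$. So $g(y)\le y+0.3$ for $y\le0.1$.
Consequently
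\[
\omega_j(q)^2\le W_j:=q_j+c_j\epsilon_j,\qquad
c_j=\begin{cases}3/10&\text{if }q_j\le\epsilon_j/10,\\ 1/3&\text{otherwise.}\end{cases}
\]

\noindent{\bf Second step: an inequality for triples.}
We claim that any three distinct indices, say $1,2,3$, satisfy
\[
K:=\sqrt{W_1W_2W_3}\,\Bigl(\frac{c_1}{W_1}+\frac{c_2}{W_2}+\frac{c_3}{W_3}\Bigr)\le\kappa .
\]
Let $W_3$ be the smallest of the three. With $s=1-q_1-q_2$ we have
$\epsilon_1+\epsilon_2\le(1-s)s+s^2=s$, so $W_1+W_2\le1$. Each of
$\epsilon_1,\epsilon_2$ is at most $\epsilon_3-q_1q_2+q_3$. Hence
\[
W_1W_2=q_1q_2+c_1\epsilon_1W_2+c_2\epsilon_2q_1
\le q_1q_2+\tfrac13\max(\epsilon_1,\epsilon_2)\le\epsilon_3+q_3/3 .
\]
Put $r=\sqrt{W_1W_2/W_3}$. Then $K\le c_3r+(W_1+W_2)/(3r)$, and $W_1+W_2\le2r^2$. If
$r\le1/\sqrt2$, it follows that $K\le r<\kappa$.

Otherwise use $K\le c_3r+1/(3r)$. This bound is convex in $r$, and is at most
$1/\sqrt2$ at $r=1/\sqrt2$. Now $r^2\le(\epsilon_3+q_3/3)/(q_3+c_3\epsilon_3)$, which is
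at most $10/3$ if $c_3=3/10$, and at most $31/13$ if $c_3=1/3$. At these endpoints the
bound equals $4/\sqrt{30}<0.7304$ and $44/(3\sqrt{403})<0.7307$ respectively. The claim
follows.

Let $\beta_j=q_j/\sqrt{W_j}$. By the claim,
\begin{equation}\label{eq:beta}
1-\sum_j\beta_j^2=\sum_j\frac{q_jc_j\epsilon_j}{W_j}
=\sum_{i<j<l}q_iq_jq_l\Bigl(\frac{c_i}{W_i}+\frac{c_j}{W_j}+\frac{c_l}{W_l}\Bigr)
\le\kappa e_3(\beta).
\end{equation}

\noindent{\bf Third step: choosing $q$.}
Consider the probability vectors with $q_j\ge(b_j/\|b\|_1)^2$ for all $j$. They form a
nonempty compact convex set. Since $\sqrt{q_j}\le\omega_j(q)\le1$, the continuous map
$q\mapsto(b_j\omega_j(q))_j/\sum_lb_l\omega_l(q)$ takes this set to itself. By Brouwer's
theorem there are $q$ and $t>0$ with $q_j=tb_j\omega_j(q)$ for all $j$. Then
$\beta\le tb$, and \eqref{eq:beta} gives $1\le t^2\sum_jb_j^2+\kappa t^3e_3(b)$. This
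forces $t\ge1$. So $b_j\omega_j(q)/q_j\le1$ for all $j$, and $b$ is admissible. \qed

\subsection{Proof of Lemma~\ref{lem:row}}
Let
\[
\gamma(x)=\frac{x+(1-x)\log(1-x)}{x^2}=\sum_{m\ge0}\frac{x^m}{(m+1)(m+2)}
=\int_0^1\frac{1-y}{1-xy}\,dy .
\]
This function is increasing and convex. Its reciprocal is concave, being a multiple of
a harmonic mean of affine functions. We have $\gamma(0)=1/2$,
$\gamma(1/2)=2-2\log2=0.61370\ldots$ and $\gamma'(1/2)=12\log2-8=0.31776\ldots$.

Write $\Sigma=N\sum_ja_j^2+\kappa e_3(a)$ and $\ell(x)=N-\kappa/2+\kappa x/3$. By
Newton's identities and the definition of $N$,
\begin{equation}\label{eq:sums}
\Sigma=\frac\kappa6+\sum_ja_j^2\ell(a_j),\qquad
\sum_ja_j^2\gamma(a_j)=1+\log\frac N{\sqrt2}.
\end{equation}
In particular $N\ge\sqrt2/e>\kappa/2$, so $\ell>0$ on $[0,1]$. We compare the two sums
by a technical lemma.

\begin{lemma}\label{lem:tangent}
Let $0<s\le1/2$ and $u=1-2s$. If $N\le0.7115+0.268u$, then
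$\ell(x)\le\gamma(x)\ell(s)/\gamma(s)$ for $0\le x\le s$.
\end{lemma}
\begin{proof}
Let $g_m=(m+1)/((m+2)(m+3))$ be the Taylor coefficients of $\gamma'$. For $m\ge1$, the
$m$th coefficient of $\gamma$ is at most $g_m$, and $g_{m-1}\le\frac98g_m$. So all
nonconstant coefficients of $\gamma(s)-(2.52-1.2s)\gamma'(s)$ are negative. This
function is positive at $1/2$, and therefore on $[0,1/2]$. The hypothesis gives
$\ell(s)\le\frac\kappa3(1.92+0.6u)=\frac\kappa3(2.52-1.2s)$. Hence
$\ell(s)\gamma'(s)\le\frac\kappa3\gamma(s)$, and by convexity
$\gamma(x)\ge\gamma(s)-(s-x)\gamma'(s)\ge\gamma(s)\ell(x)/\ell(s)$.
\end{proof}

We prove $\Sigma\le N^3$ in three cases. Let
$\xi(t)=(1-e^{-2t})/(2t)=\int_0^1e^{-2ty}dy$. This function is convex, and
$\xi(t)\le1-t+2t^2/3$ for $t\ge0$.

\medskip\noindent{\bf Case 1: all $a_j\le1/2$.}
By \eqref{eq:sums}, $N=e^{-t}/\sqrt2$ with $0\le t\le1-\log2$.
Lemma~\ref{lem:tangent} with $s=1/2$ gives $\Sigma\le N/2-t(N-\kappa/3)/\gamma(1/2)$.
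This is at most $N^3$ provided that
\[
\gamma(1/2)\,\xi(t)+\tfrac{\sqrt2}3\kappa e^t\le1 .
\]
The left side is convex in $t$, and is less than $0.96$ at both ends of the interval.

\medskip
In the remaining cases let $a_1=1-s>1/2$ and $u=1-2s$. Put
\[
M=\sqrt2\,s^s(1-s)^{1-s},\qquad R^2=s^2+(1-s)^2=\frac{1+u^2}2,\qquad D=s^2\gamma(s)<0.154 .
\]
Here $M$ is the value of $N$ for the vector $(1-s,s)$. Define $t$ by
$\sum_{j>1}a_j^2\gamma(a_j)=D-t$. Then $0\le t\le D$ and $N=Me^{-t}$. Also
\begin{equation}\label{eq:M}
\log(2M^2)=(1+u)\log(1+u)+(1-u)\log(1-u)\ge u^2+u^4/6,
\end{equation}
and so $\Delta:=M^2-R^2\ge u^4/3$.

\medskip\noindent{\bf Case 2: $u\ge0.6$.}
Here $D<0.022$, while $\log(M^2/R^2)\ge u^2-\log(1+u^2)>0.05$. So $N\ge R$. With
$e'=e_2(a_2,\dots,a_n)$ we have $\sum_ja_j^2=R^2-2e'$ and $e_3(a)\le e'$. Hence
$\Sigma\le NR^2-(2N-\kappa)e'\le N^3$.

\medskip\noindent{\bf Case 3: $0<u<0.6$.}
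By \eqref{eq:M}, $M$ is convex in $u$. It is less than $0.708$ at $u=0$ and less than
$0.858$ at $u=0.6$. So $N\le M\le0.7115+0.268u$, and Lemma~\ref{lem:tangent} applies to
$a_2,\dots,a_n$. Since $\kappa/6+a_1^2\ell(a_1)+s^2\ell(s)=NR^2$, we get
\[
\Sigma\le NR^2-t\,\ell(s)/\gamma(s).
\]
Now $\ell(s)=N-\kappa(2+u)/6$, and by Cauchy--Schwarz
$\kappa(2+u)/6\le\kappa\sqrt{10}\,R/6\le0.3853M$. Therefore
\[
\Sigma/N-N^2\le t\,h(t)-\Delta,\qquad\text{where}\quad
h(t)=2M^2\xi(t)-\frac{1-0.3853e^t}{\gamma(s)} .
\]
It remains to show that $t\,h(t)\le\Delta$. Using $2M^2\ge1$, $\gamma(s)\ge1/2$ and
$t<0.154$,
\[
h(t)-h(0)\le-t+2t^2/3+0.771(e^t-1)\le-0.89t+0.84t\le0 .
\]
Concavity of $1/\gamma$ gives $1/\gamma(s)\ge(1-u)/\gamma(1/2)+2u$, and so
$0.6147/\gamma(s)\ge1+0.227u$. Since $2M^2=1+u^2+2\Delta$,
\[
h(t)\le h(0)\le2\Delta+u(u-0.227).
\]
If $u\le0.227$, then $t\,h(t)\le2D\Delta\le\Delta$. If $u>0.227$, then $D<0.09$. The
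inequality $u-c\le4u^3/(27c^2)$, with $c=0.227$, gives
$u(u-0.227)\le2.9u^4\le8.7\Delta$. Hence $t\,h(t)\le0.09\cdot10.7\,\Delta\le\Delta$. \qed

\end{document}
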